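\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sr}{\mathsf r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pv}{\mathrm{p.v.}}
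\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{Sharp cubic lifespan for the sublinear $\alpha$-SQG\\ sharp front problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study patches close to a disc for the $\alpha$-SQG equations with $\alpha\in(0,1)$. A boundary that is $\eps$-close to a circle in $H^s$, with $s>(3+\alpha)/2$, is shown to remain $O(\eps)$-close for a time of order $\eps^{-3}$. This covers $H^2$ boundaries. We also prove that the exponent $3$ is optimal. For a dense set of $\alpha$ the stability time is exactly of order $\eps^{-3}$, and for Baire generic $\alpha$ it admits no lower bound $c\,\eps^{-3}\log(1/\eps)$. The lower bound comes from a quartic modified energy in arclength variables. The upper bound comes from a resonance between two waves and the fluid particles on the boundary.
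\end{abstract}

{\small\tableofcontents}

\section{Presentation of the problem}

The generalized surface quasi-geostrophic equations
\begin{equation}
\pa_t\theta+\mathbf v\cdot\nabla\theta=0,\qquad \mathbf v=\nabla^\perp|D|^{\alpha-2}\theta,
\end{equation}
interpolate between the 2D Euler equation ($\alpha=0$) and the SQG equation ($\alpha=1$). Throughout the paper $\alpha\in(0,1)$. A \emph{patch}, or sharp front, is a solution that is the characteristic function of a moving bounded domain. Let $Z(t,\cdot):\T\to\mathbb C$ parametrize its boundary counterclockwise, where $\T=\R/2\pi\mathbb Z$, and put $\fint=\frac1{2\pi}\int_{-\pi}^{\pi}$. After a constant rescaling of time, the velocity is
\begin{equation}\label{velocity}
\mathbf v(X)=-\fint\frac{Z'(y)}{|X-Z(y)|^\alpha}\,\dd y .
\end{equation}
Discs are stationary. A radial perturbation $Z=(1+h(t,x))e^{\ii x}$ of the unit circle moves with the normal component of \eqref{velocity} if and only if
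\begin{equation}\label{eqh}
(1+h(x))\,h_t(x)=-\fint\frac{\Im\big(Z'(x)\overline{Z'(y)}\big)}{|Z(x)-Z(y)|^\alpha}\,\dd y .
\end{equation}

\subsection{Results of the manuscript}

Montalto, Murgante and Scrobogna \cite[Theorem 1.1]{MMS} proved that solutions of \eqref{eqh} of size $\eps$ in $H^s$ keep that size for a time of order $\eps^{-2}$, provided $s$ exceeds a large, unspecified threshold. Our first result improves both the time and the regularity.

\begin{theorem}[Cubic lifespan]\label{thm1}
Let $\alpha\in(0,1)$ and $s>(3+\alpha)/2$. There are $\eps_0,c,K_0>0$ such that, if $\norm{h_0}_{H^s}\le\eps<\eps_0$, then \eqref{eqh} has a unique solution with $h(0)=h_0$ in
\[
C([-T,T];H^s(\T;\R)),\qquad T=c\,\eps^{-3},
\]
and $\norm{h(t)}_{H^s}\le K_0\eps$ for $|t|\le T$.
\end{theorem}

Define the \emph{stability time} $T_{\alpha,s}(\eps,K)$ as the supremum of those $T$ for which every datum with $\norm{h_0}_{H^s}\le\eps$ generates a solution on $[-T,T]$ satisfying $\norm{h(t)}_{H^s}\le K\eps$. Theorem \ref{thm1} says that $T_{\alpha,s}(\eps,K_0)\ge c\,\eps^{-3}$. The second result shows that no larger exponent is possible, however large $s$ and $K$ are.

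\begin{theorem}[Optimality of the exponent]\label{thm2}
There are a countable dense set $\mathcal D\subset(0,1)$ and a dense $G_\delta$ set $\mathcal G\subset(0,1)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Let $\alpha\in\mathcal D$ and $s>(3+\alpha)/2$. There is $C=C(\alpha,s)$ such that, for every $K\ge2$ and all sufficiently small $\eps$,
\[
T_{\alpha,s}(\eps,K)\le C(\log K)\,\eps^{-3}.
\]
\item Let $\alpha\in\mathcal G$, $s>(3+\alpha)/2$ and $K\ge2$. Then
\[
\liminf_{\eps\to0}\frac{\eps^3\,T_{\alpha,s}(\eps,K)}{\log(1/\eps)}=0 .
\]
\end{enumerate}
\end{theorem}

In particular, almost global stability, meaning stability up to time $\eps^{-N}$ for every $N$, fails for Baire generic $\alpha$. This does not exclude it for Lebesgue almost every $\alpha$. Theorem \ref{thm2} concerns growth of the norm and does not assert that a singularity forms. We also do not claim that the regularity in Theorem \ref{thm1} is optimal: the scaling exponent is $3/2$, and the range $3/2<s\le(3+\alpha)/2$ is not treated.

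\paragraph{Ideas of the proof}

\subparagraph{The arclength unknown} Let $u$ be the angle between the boundary and the concentric circles, as a function of normalized arclength. It solves a transport equation with constant coefficient dispersion. The transport field is Lipschitz, and the remaining terms lose no derivatives, as soon as $u\in H^r$ with $r=s-1>(1+\alpha)/2$.

\subparagraph{Energy estimate} The Hamiltonian structure in the radial variable yields a quartic functional that is conserved up to degree five. We rewrite its Taylor polynomial in terms of $u$ and prove that its coefficients are Lipschitz on dyadic scales. This gives a quintic energy estimate without loss of derivatives.

\subparagraph{Resonance with the boundary particles} In the frame that rotates with the disc, the linear frequencies are $\omega(j)\sim j^\alpha$. For a dense set of $\alpha$ there are integers with $\omega(c)=2\omega(a)$. Since $c\ne2a$, this is not a resonance among waves. However, waves of amplitude $\eps$ with wave numbers $a$ and $c$ create a stationary velocity of size $\eps^3$ along the boundary, which depends on the position. The amplitudes can be chosen so that all detuning of size $\eps^2$ cancels. Particles then accumulate exponentially on the time scale $\eps^{-3}$, and a high frequency ripple carried by them is amplified.

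\paragraph{Overview of the literature}

\subparagraph{Local theory} Local existence in Sobolev spaces is due to Gancedo \cite{Ga}, and Gancedo and Patel \cite{GP} reached $H^2$ for $\alpha\in(0,1)$. The exponent $(3+\alpha)/2$ is that of the local theory of Ai and Avadanei \cite{AA} for fronts on the line. Tangent angle and arclength variables are classical for interfaces \cite{HLS}. For $\alpha$-patches, Kiselev and Luo \cite{KL} used the tangential and normal components of the arclength derivative of the velocity, as we do in Section \ref{sec:arc}.

\subparagraph{Normal forms} The quadratic lifespan was proved in \cite{BCGS} for $\alpha\in(1,2)$ and in \cite{MMS} for $\alpha\in(0,1)$. Quasi-periodic patches were constructed in \cite{HHM,GIP}. Lifespans of at least $\eps^{-3}$ at high regularity are known for gravity water waves \cite{BFP} and for radially homogeneous SQG solutions \cite{CCZ}. Our energy follows the modified energy method \cite{HITW}, with a quartic correction of the kind used in \cite{CKSTT}.

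\subparagraph{Growth of Sobolev norms} Maspero and Murgante \cite{MM} discovered that a resonant transport term produces growth in a quasilinear model with sublinear dispersion, and \cite{LMMT} extended this to water waves with constant vorticity. We borrow that mechanism. From \cite{MM} we also take the control of a two-mode solution by a partial normal form, an $L^2$ estimate and interpolation. In \cite{MM} the resonant velocity is quadratic in the amplitude. Here it is cubic, so one has to prove that it does not vanish and that the larger quadratic terms can be cancelled.

\section{Background on the contour equation}

\subsection{The Hamiltonian formalism}

Put $f=h+h^2/2$ and $\sr=1+h=\sqrt{1+2f}$. The mean of $f$ measures the area and is conserved. If $Z(t)$ is a solution, so is $R^{-1}Z(R^\alpha t)$. We may therefore assume $\fint f=0$, at the price of changing the constants in Theorem \ref{thm1}. We write $f=\sum f_je^{\ii jx}$, $\delta_zf(x)=f(x)-f(x-z)$, $d(z)=|2\sin(z/2)|$, and
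\[
\lambda(j)=\fint\frac{\cos jz}{d(z)^\alpha}\,\dd z,\qquad P(j)=\fint\frac{1-\cos jz}{d(z)^{2+\alpha}}\,\dd z,\qquad\Lambda=\lambda(D).
\]
The unit circle rotates with angular velocity $-\lambda(1)$. In the frame rotating with it, \eqref{eqh} becomes
\begin{equation}\label{ham}
f_t=-\pa_x\nabla H(f),\qquad H=\frac12\fint\!\!\fint\int_{-1/2}^{f(x)}\!\int_{-1/2}^{f(x-z)}\mathcal K\,\dd p'\dd p\,\dd z\,\dd x+\frac{\lambda(1)}2\fint f^2,
\end{equation}
where $\mathcal K=|\sqrt{1+2p}\,e^{\ii z}-\sqrt{1+2p'}|^{-\alpha}$ and gradients refer to the measure $\dd x/2\pi$. Indeed, $\nabla H-\lambda(1)f$ is the stream function on the boundary; see also \cite[Proposition 2.1]{HHM}. In the same frame, the polar angle of a boundary particle solves $\dot x=\cA(f;x)$, with
\begin{equation}\label{angular}
\cA(f;x)=\lambda(1)-\frac1{\sr(x)}\fint\frac{\sr(x-z)\cos z-\sr'(x-z)\sin z}{|Z(x)-Z(x-z)|^\alpha}\,\dd z .
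\end{equation}
The integrands in \eqref{eqh} and \eqref{angular} are $d^{-\alpha}$ times analytic functions of $\delta_z\sr/d$ and of the values of $\sr,\sr'$. Hence both expressions are analytic near $0$ as maps $H^{k+1}\to H^k$, for $k>1/2$.

A subscript $p$ on a functional or a map denotes its Taylor term of degree $p$. The \emph{symbol} of $F_p=\sum_{j_1+\dots+j_p=0}e(j)f_{j_1}\cdots f_{j_p}$ is the symmetric function $e$, and similarly for maps. Set
\begin{gather*}
\beta=\tfrac14(2+\alpha)\lambda(1)>0,\qquad Q(k,l)=P(k)+P(l)-P(k+l),\\
q(k_1,k_2,k_3)=\sum_iP(k_i)-\sum_{i<j}P(k_i+k_j)+P(k_1+k_2+k_3).
\end{gather*}

\begin{lemma}[Taylor expansion]\label{taylor}
For some constants $c_1,c_2,c_3$,
\begin{gather*}
H_2=\frac12\fint f\Lambda f,\qquad H_3=\frac\beta3\fint f^3-\frac\alpha4\fint f^2\Lambda f,\\
H_4=\frac\alpha{48}\fint\!\!\fint\frac{(\delta_zf)^4}{d^{2+\alpha}}+\fint\big(c_1f^4+c_2f^3\Lambda f+c_3f^2\Lambda f^2\big).
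\end{gather*}
The first term of $H_4$ has symbol $\frac\alpha{24}q(j_2,j_3,j_4)$. With $N=\max|j_i|$, the symbols of $\cA_1,\cA_2,\cA_3$ are respectively $2\beta+O(N^{\alpha-1})$, $\frac\alpha2Q(j_1,j_2)+O(N)$ and $O(N^{1+\alpha})$.
\end{lemma}

\begin{proof}
Since $\mathcal K$ is symmetric in $(p,p')$, the first term of $H$ equals
\[
\fint W(f)-\frac14\fint\!\!\fint\iint_{[f(x-z),f(x)]^2}\mathcal K,
\]
where $W(p)$ is its value at the constant function $p$. By scaling, $W$ is a multiple of $(1+2p)^{2-\alpha/2}$. Also $W''(0)=\lambda(0)-\lambda(1)$, so $W'''(0)=-\alpha(\lambda(0)-\lambda(1))$. Up to cubic terms,
\[
\mathcal K=d^{-\alpha}\big((1+2p)(1+2p')\big)^{-\alpha/4}\Big(1-\frac\alpha2\frac{(p-p')^2}{d^2}\Big).
\]
Integrating in $p,p'$ and using $\alpha\lambda(0)=(2-\alpha)\lambda(1)$ gives $H_2,H_3,H_4$.

Insert the same expansion in \eqref{angular}. The linear terms are $(1+\frac\alpha2)\lambda(1)f(x)$ and, after an integration by parts, convolutions with $d^{-\alpha}$ times a trigonometric polynomial. The symbols of the latter are $O(N^{\alpha-1})$ by Lemma \ref{disp} below. The quadratic terms are $\frac\alpha2\fint(\delta_zf)^2d^{-2-\alpha}$ and terms with symbol $O(N)$. The cubic symbols are bounded by $CN+C\int\min(1,N^2z^2)(1+N|z|)|z|^{-2-\alpha}\dd z\lesssim N^{1+\alpha}$.
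\end{proof}

\subsection{The linear problem}

The linearization of \eqref{ham} is $f_t+\ii\omega(D)f=0$, with $\omega(j)=j\lambda(j)$. The classical formula $\lambda(j)=\pi^{-1}\sin(\pi\alpha/2)B(|j|+\frac\alpha2,1-\alpha)$, where $B$ is the Beta function, extends $\lambda$ and $\omega$ to real arguments:
\begin{equation}\label{laplace}
\lambda(\xi)=\frac{\sin(\pi\alpha/2)}\pi\int_0^\infty e^{-|\xi|y}k(y)\,\dd y,\qquad k(y)=(2\sinh(y/2))^{-\alpha}.
\end{equation}
We write $\jp\xi=\max(1,|\xi|)$.

\begin{lemma}[The dispersion relation]\label{disp}
On $(0,\infty)$ one has $|\lambda^{(n)}|\lesssim_n\jp\xi^{\alpha-1-n}$, $\omega'\approx\jp\xi^{\alpha-1}$ and $-\omega''\approx\jp\xi^{\alpha-2}$. Moreover
\begin{gather}
\omega(x)+\omega(y)-\omega(x+y)\approx x^\alpha\quad\text{for }\tfrac14\le x\le y,\label{three}\\
\alpha(1+\alpha)P(j)=(j^2-\alpha^2/4)\lambda(j)+\alpha^2\lambda(0)/4.\label{Pformula}
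\end{gather}
Locally uniformly in $\alpha$, $\omega(j)\sim\omega_\infty j^\alpha$ and $P(j)\sim P_\infty j^{1+\alpha}$ as $j\to\infty$, with $\omega_\infty,P_\infty>0$.
\end{lemma}

\begin{proof}
The bounds and asymptotics of $\lambda$ follow from \eqref{laplace}. An integration by parts shows that $\omega''(\xi)$ is a positive multiple of $\int_0^\infty y^2k'(y)e^{-\xi y}\dd y$. Here $k'<0$, $k'\sim-\alpha y^{-1-\alpha}$ at $0$, and $k'$ decays exponentially. This gives the bound on $\omega''$, and then the one on $\omega'$. The left side of \eqref{three} equals $-\int_0^x\!\int_0^y\omega''(t+t')\,\dd t'\dd t$ and is at most $\omega(x)$, which proves \eqref{three}. For \eqref{Pformula}, integrate $(d^{-\alpha})''=\alpha(1+\alpha)d^{-2-\alpha}-\frac{\alpha^2}4d^{-\alpha}$ against $1-\cos jz$.
\end{proof}

\section{Functional setting}

We write $\norm u_k^2=\sum\jp j^{2k}|u_j|^2$. The projection on functions of zero mean is $\Pi^\perp$, its range in $H^k$ is $H^k_0$, and $\pa^{-1}w$ is the primitive of $\Pi^\perp w$ with zero mean. Put $r=s-1>(1+\alpha)/2$ and fix $\gamma,r_0$ with
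\begin{equation}\label{param}
\gamma>\alpha/2,\qquad b:=r_0-\gamma>1/2,\qquad r_0<\min(1,r).
\end{equation}
We use the standard inequalities
\begin{equation}\label{products}
\begin{gathered}
\norm{\delta_zu}_{k-\gamma}\lesssim|z|^\gamma\norm u_k,\qquad\norm{vw}_k\lesssim\norm v_b\norm w_k\quad(|k|\le b),\\
\norm{v_1\cdots v_n}_k\le n^kC^n\sum_i\norm{v_i}_k\prod_{l\ne i}\norm{v_l}_b\quad(k\ge0),
\end{gathered}
\end{equation}
where $C$ does not depend on $k,n$.

\begin{definition}[Tame maps]
A map $\Phi$ is \emph{tame with gain $m$} if there is $\delta>0$ such that, for every $k\ge r_0$, it is holomorphic from $\{u\in H_0^k(\T;\mathbb C):\norm u_{r_0}<2\delta\}$ to $H^{k+m}$ and
\[
\norm{\Phi(u)-\Phi(0)}_{k+m}\lesssim_k\norm u_k,\qquad\norm{\dd\Phi(u)w}_{r_0-1+m}\lesssim\norm w_{r_0-1}.
\]
\end{definition}

By Cauchy's estimates, the Taylor remainders of a tame map satisfy
\begin{equation}\label{cauchy}
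\norm{\Phi_{\ge n}(u)}_{k+m}\lesssim_{k,n}\norm u_{r_0}^{n-1}\norm u_k\qquad\text{for }\norm u_{r_0}\le\delta,\ n\ge1 .
\end{equation}

\subsection{Classes of symbols}

For $\xi_1+\dots+\xi_p=0$, let $N_1\ge\dots\ge N_p$ be the numbers $\jp{\xi_i}$ in decreasing order, so that $N_1\approx N_2$. A weight $W$ is a product of powers of the $N_i$. We write $\xi_{kl}=\xi_k+\xi_l$, and $\mathbf e_i$ for the coordinate vectors.

\begin{definition}[Symbols]\leavevmode
\begin{enumerate}[(i)]
\item $\cL_p(W)$ consists of the symmetric functions on the integer points with $\sum j_i=0$ such that
\[
|e(j)|\lesssim W,\qquad|e(j+\mathbf e_i-\mathbf e_k)-e(j)|\lesssim W/\min(\jp{j_i},\jp{j_k}).
\]
\item $\Gamma(W)$ consists of the smooth symmetric functions on the plane $\xi_1+\xi_2+\xi_3=0$ such that $e[k,l]:=e(k,l,-k-l)$ satisfies $|\pa_k^m\pa_l^ne[k,l]|\lesssim W\jp k^{-m}\jp l^{-n}$ where $\jp{k+l}\gtrsim N_1$.
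\item $\cT$ consists of those $\chi\in\Gamma(1)$ for which there is $\chi^0$, with $|\pa_l^n\chi^0(l)|\lesssim\jp l^{-n}$, such that for $\jp k\gg\jp l$ the function $\chi[k,l]-\chi^0(l)$ obeys the bounds in (ii) with $W=(\jp l/\jp k)^{1-\alpha}$.
\end{enumerate}
\end{definition}

Symbols in $\cL_p(W)$ will be set to zero when an index vanishes, which preserves the class. Cubic symbols given by a formula are multiplied by a smooth cutoff in each $\xi_i$, vanishing for $|\xi_i|\le1/4$ and equal to one for $|\xi_i|\ge1/2$. Weights multiply under products, and $\Gamma(W)\subset\cL_3(W)$.

For $p=4$ we work in the sector $|\xi_1|\ge\dots\ge|\xi_4|$, with $\xi_2,\xi_3,\xi_4$ as coordinates, and write
\[
e=\cO(W)\qquad\text{if}\qquad|e|+\sum_{i=2}^4N_i|\pa_ie|\lesssim W .
\]
A symmetric continuous function that is $\cO(W)$ in this sector, for $|\xi_4|\ge1$, defines an element of $\cL_4(W)$.

\begin{lemma}[Action on transport terms]\label{transport}
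Let $k\ge r_0$, let $2\le p\le4$, and let $F$ have symbol $e\in\cL_p(N_1^{2k})$. Then $|F(u)|\lesssim\norm u_k^2\norm u_{r_0}^{p-2}$ and
\begin{align*}
|\dd F(u)[Vu']|&\lesssim\big(\norm V_{b+1}\norm u_k+\norm V_{k+1-\gamma}\norm u_{r_0}\big)\norm u_k\norm u_{r_0}^{p-2},\\
|\dd F(u)[R]|&\lesssim\norm R_k\norm u_k\norm u_{r_0}^{p-2}+(p-2)\norm R_{r_0}\norm u_k^2\norm u_{r_0}^{p-3}.
\end{align*}
\end{lemma}

\begin{proof}
For the first and last bounds, estimate the two highest frequencies in $\ell^2$ and the others in $\ell^1$. For the remaining one,
\[
\dd F(u)[Vu']=\ii\sum_{n+j_1+\dots+j_p=0}m(n,j)V_nu_{j_1}\cdots u_{j_p},\qquad m=\sum_ij_ie^{(i)},\quad e^{(i)}=e(j+n\mathbf e_i).
\]
Order $|j_1|\ge|j_2|\ge\cdots$. Summing unit differences when $|n|\le|j_i|/2$, and using the size bound otherwise, gives $|e^{(i)}-e^{(1)}|\lesssim|j_1|^{2k}|n|/|j_i|$. Since
\[
m=\sum_{i\ge2}j_i(e^{(i)}-e^{(1)})-ne^{(1)},
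\]
we obtain $|m|\lesssim|n||j_1j_2|^k$ when $|j_2|\ge|j_1|/2p$. Otherwise $|n|\approx|j_1|$ and all frequencies in $e^{(1)}$ are $O(|j_2|)$. As $2k>1$, we then have $|m|\lesssim|j_2||j_1|^{2k}\lesssim|n|^{k+1-\gamma}|j_1|^k|j_2|^\gamma$. Young's inequality and $b>1/2$ conclude the proof.
\end{proof}

\subsection{Symbolic calculus}

We use the bracket $\{F,G\}=\dd F[-\pa_x\nabla G]$, and we put
\[
\Omega_p=\sum_{i=1}^p\omega(\xi_i),\qquad\cM_p=\sum_{i=1}^p\mu(\xi_i),\qquad\mu(\xi)=\xi|\xi|^{2s}.
\]

\begin{lemma}[Brackets of cubic forms]\label{brackets}
Let $F,G$ be cubic forms with symbols $e$ and $\chi\in\cT$.
\begin{enumerate}[\rm(a)]
\item If $e\in\cT$, the symbol of $\{F,G\}$ is in $\cL_4(N_3^\alpha N_4)$.
\item If $e\in\Gamma(N_1^{2s}N_3^{1-\alpha})$, it is in $\cL_4(N_1^{2s}N_3N_4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a constant, the symbol is the sum over the six pairs $\{k,l\}$ of
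\[
T_{kl}=\xi_{kl}\,e[\xi_i,\xi_m]\,\chi[\xi_k,\xi_l],\qquad\{i,m,k,l\}=\{1,2,3,4\}.
\]
Put $w=1$ in case (a) and $w=N_1^{2s}N_3^{1-\alpha}$ in case (b). The goal is $\cO(wN_3^\alpha N_4)$. Let $\Sigma=T_{14}+T_{24}+T_{34}$ and $\Sigma'=T_{23}+T_{13}+T_{12}$. Exchanging $e$ and $\chi$ turns $\Sigma$ into $-\Sigma'$.

\emph{Step 1: $\Sigma,\Sigma'=\cO(wN_3)$.} The terms $T_{12}$ and $T_{34}$ satisfy this bound separately, because $\pa_2$ keeps $\xi_{12}$ fixed, and the factor $\xi_{kl}$ compensates any loss $\jp{\xi_{kl}}^{-1}$ caused by a derivative. If $N_1\lesssim N_3$, the other four terms satisfy it separately as well. If $N_1\gg N_3$, the symmetry of the symbols gives
\[
T_{14}+T_{24}=\xi_{24}\,e[\xi_{24},\xi_3]\,\chi[\xi_2,\xi_4]-\xi_{23}\,e[\xi_2,\xi_3]\,\chi[\xi_{23},\xi_4].
\]
The high frequency arguments in the two products differ by $O(N_3)$. By the fundamental theorem of calculus, the difference is $\cO(wN_3)$. The same applies to $T_{13}+T_{23}$. This proves the lemma where $N_3\lesssim N_4$.

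\emph{Step 2: $N_3\gg N_4$.} In $\Sigma$, write $\chi[\xi_k,\xi_4]=\chi^0(\xi_4)+\chi^1[\xi_k,\xi_4]$. The function $\chi^1[k,l]$ is still invariant under $k\mapsto-k-l$. Step 1 thus applies to it with the extra factor $(N_4/N_3)^{1-\alpha}$, which suffices. The coefficient of $\chi^0(\xi_4)$ is
\[
2\xi_4e[\xi_2,\xi_3]+\xi_{24}\big(e[\xi_{24},\xi_3]-e[\xi_2,\xi_3]\big)+\xi_{34}\big(e[\xi_2,\xi_{34}]-e[\xi_2,\xi_3]\big)=\cO(wN_4).
\]
In case (a), $\Sigma'$ is handled in the same way. In case (b), the factor $e$ in each term of $\Sigma'$ contains $\xi_4$, so Step 1 already gives $\Sigma'=\cO(N_1^{2s}N_4^{1-\alpha}N_3)$.
\end{proof}

\begin{lemma}[Four wave interactions]\label{four}
At nonzero integers, $\Omega_4$ vanishes exactly on the permutations of $(j,-j,k,-k)$, which we call the \emph{resonant set}. Elsewhere $|\Omega_4|\gtrsim N_1^{-2}$. The quotient $\cM_4/\Omega_4$ extends to an element of $\cL_4(N_1^{2s}N_3^{1-\alpha})$.
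\end{lemma}

\begin{proof}
Take $\xi_1>0$ and put $(w,y,x)=(|\xi_2|,|\xi_3|,|\xi_4|)$. If $\xi_2,\xi_3,\xi_4<0$, then $|\Omega_4|\gtrsim y^\alpha$ by \eqref{three} and subadditivity. Also $\Omega_4=\cO(y^\alpha)$ and $\cM_4=\cO(w^{2s}y)$, so the bound follows.

Otherwise $\xi_4>0>\xi_2,\xi_3$ and $\xi_1=w+y-x$. For $\phi=\omega$ or $\mu$,
\[
\sum_i\phi(\xi_i)=(y-x)(w-x)I_\phi,\qquad I_\phi=\int_0^1\!\!\int_0^1\phi''(\zeta)\,\dd t\,\dd t',\quad\zeta=x+t(y-x)+t'(w-x).
\]
The quotient $I_\mu/I_\omega$ is the required extension. We have $|I_\mu|\lesssim w^{2s-1}$. Restricting to $t'\le y/w$ gives $|I_\omega|\gtrsim y^{\alpha-1}/w$. Finally, $\phi''$ has constant sign, $|\phi'''(\zeta)|\lesssim|\phi''(\zeta)|/\zeta$, and $\zeta\ge\max(x,ty,t'w)$. Hence $x|\pa_xI_\phi|+y|\pa_yI_\phi|+w|\pa_wI_\phi|\lesssim|I_\phi|$.
\end{proof}

\begin{lemma}\label{hsymbols}
Let $h_3,h_4$ be the symbols of $H_3,H_4$. Then $h_3\in\cT$, $h_3/\Omega_3\in\cT\cap\Gamma(N_3^{-\alpha})$ and $h_4\in\cL_4(N_3^\alpha N_4)$.
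\end{lemma}

\begin{proof}
We have $h_3=\frac\beta3-\frac\alpha{12}\sum\lambda(\xi_i)$ and $\Omega_3[k,l]=\omega(l)-\int_0^l\omega'(k+t)\,\dd t$. The first two claims follow from Lemma \ref{disp}.

For $h_4$, modify $\lambda$ on $0<|\xi|<1$ so that it is smooth and even, and extend $P$ by \eqref{Pformula}. The terms $1$, $\lambda(\xi_i)$ and $\lambda(\xi_{ik})$ are $\cO(N_4)$, because $\jp{\xi_{i4}}\gtrsim N_i/N_4$ and every pair sum is $\pm\xi_{i4}$ for some $i$. Next,
\[
q(\xi_2,\xi_3,\xi_4)=\int_0^{\xi_3}\!\!\int_0^{\xi_4}\big(P''(\xi_2+t+t')-P''(t+t')\big)\,\dd t'\dd t .
\]
The integral of $|P''|$ over an interval of length $L$ is $O(L^\alpha)$. Hence $|q|\lesssim N_3^\alpha N_4$ and $|\pa_4q|\lesssim N_3^\alpha$. The derivatives $\pa_2q$ and $\pa_3q$ are sums of integrals of $P''$ over intervals of length $|\xi_4|$. If $N_3\gg N_4$, these intervals lie at distance $\gtrsim N_3$ from $0$. In every case both derivatives are therefore $O(N_4N_3^{\alpha-1})$. If $N_2\gg N_3$, the formula also gives $|\pa_2q|\lesssim N_3N_4N_2^{\alpha-2}$. So $q=\cO(N_3^\alpha N_4)$.
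\end{proof}

\section{Reduction to arclength variables}\label{sec:arc}

In this section we use the fixed frame. Given a small $f\in H_0^s$, define
\begin{equation}\label{chart}
\ell=\fint|Z_x|,\qquad\sigma(x)=x+\pa^{-1}(|Z_x|/\ell),\qquad\varphi=\arctan\Big(\frac{f_x}{1+2f}\Big)\circ\sigma^{-1},\qquad u=\Pi^\perp\varphi .
\end{equation}
In the variable $\sigma$, write $Z=\ell Y$ and $Y=\varrho e^{\ii x}$. Then
\[
\varrho_\sigma=\sin\varphi,\qquad x=\sigma+\pa^{-1}(\cos\varphi/\varrho),\qquad Y_\sigma=\ii e^{\ii(\sigma+\vartheta)},\qquad\vartheta:=x-\sigma-\varphi .
\]
Conversely, $u$ determines the mean of $\varphi$ through $\fint\sin\varphi=0$, the mean of $\varrho$ through $\fint\cos\varphi/\varrho=1$, and $\ell$ through the area. By the implicit function theorem and \eqref{products}, $\varphi$ and $\vartheta$ are tame functions of $u$ with gain $0$, while $\varrho$ and $x-\sigma$ are tame with gain $1$.

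For $s>3/2$, the $H^s$ diffeomorphisms form a topological group that acts continuously on $H^s$ and $H^{s-1}$ by composition \cite[Appendix B]{IKT}. It follows that $f\mapsto u$ is a homeomorphism between neighbourhoods of $0$ in $H_0^s$ and $H_0^r$, that it preserves smoothness, and that
\begin{equation}\label{equiv}
\norm u_r\approx_s\norm f_s\approx_s\norm h_s
\end{equation}
on these neighbourhoods.

\begin{proposition}[The equation in arclength]\label{arc}
Let $\dd\tau=\ell^{-\alpha}\dd t$. A small solution $f\in C(I;H_0^s)$ gives a solution of
\begin{equation}\label{equ}
u_\tau+\ii\omega(D)u+\Pi^\perp\big(V(u)u_\sigma\big)=R(u),
\end{equation}
and smooth small solutions of the two equations correspond to each other. Moreover:
\begin{enumerate}[\rm(i)]
\item $V$ is tame with gain $1-\gamma$, $V(0)$ is constant, and the flow of $V$ is the motion of the boundary particles in the variable $\sigma$;
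\item $R$ is tame with gain $0$ and vanishes to second order at $0$;
\item if $u$ is real and smooth, then $\dd R(u)+2\Pi^\perp S$ is compact on $H_0^r$, where $S=V_\sigma+\ell_\tau/\ell$ acts by multiplication.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1} (The equation). Let $U=-\fint Y_\sigma(\sigma-z)|\delta_zY|^{-\alpha}\dd z$, so that $\mathbf v=\ell^{1-\alpha}U$ on the boundary. Only the normal velocity is prescribed. Hence there is a real function $V$ with $(\pa_\tau+V\pa_\sigma)Z=\ell U$, and its flow moves the particles. Define real functions by
\[
S+\ii\cN=U_\sigma\overline{Y_\sigma},\qquad A=\Im(U/Y).
\]
Differentiating the equation for $Z$ in $\sigma$, and also dividing it by $Z$, we find
\[
\ell_\tau/\ell+V_\sigma=S,\qquad(\pa_\tau+V\pa_\sigma)(x-\varphi)=\cN,\qquad(\pa_\tau+V\pa_\sigma)x=A .
\]
Therefore $V=\pa^{-1}S+\text{const}$, with the constant fixed by $\fint Vx_\sigma=\fint A$, and
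\begin{equation}\label{equ0}
u_\tau+\Pi^\perp(Vu_\sigma)=\Pi^\perp(A-\cN).
\end{equation}
At linear order $u=f_x$, and $V(0)=-\lambda(1)$. So the linear part of the right side is $-\ii\omega(D)u$, and we call the rest $R$.

\textbf{Step 2} (Estimates). For $|z|\le\pi$, put $\zeta(y)=\delta_{yz}\vartheta(\sigma)$ and $e_\pm=\int_0^1e^{\pm\ii(yz+\zeta(y))}\dd y$. Then $\delta_zY\,\overline{Y_\sigma}=ze_-$, which gives
\begin{align}
S+\ii\cN&=\frac\alpha2\,\pv\fint\frac{\sgn z}{|z|^{1+\alpha}}\,\frac{e^{-\ii(z+\zeta(1))}(e_++e_-)}{(e_+e_-)^{1+\alpha/2}}\,\dd z,\label{SN}\\
A&=-\frac1\varrho\fint\frac{\cos(z+\zeta(1)+\varphi)}{|z|^\alpha(e_+e_-)^{\alpha/2}}\,\dd z.\label{Aform}
\end{align}
For $\zeta=0$ we have $e_+e_-=d(z)^2/z^2\ge4/\pi^2$. Thus $A$ is tame with gain $0$, by \eqref{products}.

Let $G^S$ and $G^\cN$ be the real and imaginary parts of the second fraction in \eqref{SN}, and expand them in powers of $\zeta$. The term $G_n$ of degree $n$ is the integral of $\zeta(y_1)\cdots\zeta(y_n)$ against a measure on $[0,1]^n$. This measure and its $z$-derivative have total variation at most $C^{n+1}$. Under $(z,\zeta)\mapsto(-z,-\zeta)$, the function $G^S$ is even and $G^\cN$ is odd. Hence $G_1^S$ and $G_2^\cN$ vanish at $z=0$, and they carry a factor $|z|$. For the higher terms, \eqref{products} gives
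\[
\norm{G_n^S}_{k-\gamma}\ \ (n\ge2),\qquad\norm{G_n^\cN}_k\ \ (n\ge3)\qquad\lesssim_k\ n^{k+1}C^n|z|^{2\gamma}\norm\vartheta_{r_0}^{n-1}\norm\vartheta_k .
\]
Since $2\gamma>\alpha$ and $\alpha<1$, all these terms are integrable against $|z|^{-1-\alpha}$. The terms with $n=0$ contribute constants. The term $G_1^\cN$ contributes $L\vartheta$, where $L$ is a Fourier multiplier of size $O(|j|^\alpha)$.

The same argument bounds the differentials. One places the variation of $\vartheta$ in $H^{r_0-1}$, or its increment in $H^{b-1}$, and all the other factors in $H^b$. Thus $S$ is tame with gain $-\gamma$, and $\cN-L\vartheta$ is tame with gain $0$. Finally, $L\vartheta=-Lu+L(x-\sigma)$, and the last term is tame with gain $0$. This proves (i) and (ii).

\textbf{Step 3} (The differential of $R$). An operator $w\mapsto\int k(\sigma,y)w(\sigma-y)\,\dd y$ is compact on $H^r$ if $k$ is smooth in $\sigma$ with values in $L^1_y$. To see this, expand $k$ in a Fourier series in $\sigma$ and use the Riemann--Lebesgue lemma. The expressions $e_+e_-$ and $\zeta(1)+\varphi$ involve $\vartheta$ only through its translates. By \eqref{Aform}, $\dd A(u)$ is therefore compact.

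To linearize $\cN$, put $T=Y_\sigma$ and rewrite \eqref{SN} as
\[
S+\ii\cN=\frac\alpha2\,\pv\fint\frac{T(\sigma-z)\big(\delta_zY\,\overline{T(\sigma)}^{\,2}+\overline{\delta_zY}\big)}{|\delta_zY|^{2+\alpha}}\,\dd z .
\]
The real part of the second summand is the integral of a multiple of $\pa_z|\delta_zY|^{-\alpha}$, so it vanishes. The real part of the first summand is then $S$. A variation $\dot\vartheta$ changes $\cN$ in three ways.
\begin{itemize}
\item Through $T(\sigma)$ it contributes $-2S\dot\vartheta$.
\item Through $T(\sigma-z)$ it contributes $\alpha\,\pv\fint\sgn z\,|z|^{-1-\alpha}\dot\vartheta(\sigma-z)\,\dd z$, which does not depend on $u$, plus an operator with kernel $O(|z|^{-\alpha})$.
\item Through $\delta_zY=z\int_0^1T(\sigma-yz)\,\dd y$ it contributes an average of $\dot\vartheta(\sigma-yz)$ with weight $O(|z|^{-\alpha})$, because $\Im(T(\sigma-z)\overline{T(\sigma)})=O(z)$.
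\end{itemize}
The operators with weight $O(|z|^{-\alpha})$ are of the compact type above. If $w$ is the variation of $u$, then $\dot\vartheta=-w$ up to a term that is smoother by one derivative. Subtracting the differential at $u=0$, where $S=0$, proves (iii).

\textbf{Step 4} (Regularity). If $f\in C(I;H^s)$ is a solution, then $f$ and $\sigma-x$ belong to $C^1(I;H^{s-1})$. So $Z$ is $C^1$ in $(\tau,\sigma)$ and $V\in C(I;H^r)$. All the products in Step 1 are defined in $H^{r-1}$, since $r>1/2$, and \eqref{SN} extends from smooth curves by density. Hence \eqref{equ} holds. On smooth functions, $f\mapsto u$ has a smooth inverse and maps one vector field to the other, which gives the converse.
\end{proof}

\begin{proposition}[Local theory]\label{local}
There is $\delta>0$ such that solutions of \eqref{equ} in the ball $\norm u_{r_0}\le\delta$ satisfy, for $k\ge r_0$,
\begin{equation}\label{apriori}
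\norm{u(\tau)}_k\le e^{C_k|\tau|}\norm{u(0)}_k,\qquad\norm{(u-\tilde u)(\tau)}_{r_0-1}\le e^{C|\tau|}\norm{(u-\tilde u)(0)}_{r_0-1}.
\end{equation}
A datum in $H_0^k$ with $\norm{u(0)}_{r_0}<\delta$ generates a unique solution, continuous in $H^k$, which exists as long as $\norm u_{r_0}<\delta$. Smooth solutions depend continuously on $\alpha$.
\end{proposition}

\begin{proof}
For smooth solutions and for Galerkin approximations, the first estimate follows from Lemma \ref{transport} with $p=2$, applied to $V-V(0)$ and $R$. For the difference $w=u-\tilde u$, tameness and \eqref{products} give
\[
\norm{(V(u)-V(\tilde u))\tilde u_\sigma}_{r_0-1}+\norm{R(u)-R(\tilde u)}_{r_0-1}\lesssim\norm w_{r_0-1}.
\]
With $\nu=r_0-1\in(-\frac12,0)$ we have $\big|j|j|^{2\nu}+l|l|^{2\nu}\big|\lesssim|j+l||jl|^\nu$. Consequently $|(Vw_\sigma,w)_{H^\nu}|\lesssim\norm V_{b+1}\norm w_\nu^2$. This proves the second estimate, and uniqueness.

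Compactness of the Galerkin approximations gives smooth solutions, and approximation of the data gives solutions that are weakly continuous in $H^k$. The first estimate, applied forward and backward from each time, makes the norm continuous and hence the solution strongly continuous. All constants are locally uniform in $\alpha$, and $\omega,V,R$ are continuous in $\alpha$. Continuity in $\alpha$ therefore follows from compactness and uniqueness.
\end{proof}

By approximation with smooth solutions, and by the continuity of \eqref{chart}, a small solution $u\in C(I;H^r_0)$ gives a solution of \eqref{eqh} in $C(I;H^s)$. It is unique by Proposition \ref{arc}.

\section{The normal form energy}

\begin{proposition}[Quintic energy estimate]\label{energy}
For every $r\ge r_0$ there is a real functional $F=F_2+F_3+F_4$, with $F_2=\frac12\norm u_r^2$ and with symbols in $\cL_p(N_1^{2r})$, such that smooth solutions of \eqref{equ} with $\norm u_{r_0}\le\delta$ satisfy
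\[
\Big|\frac\dd{\dd\tau}F(u)\Big|\lesssim_r\norm u_{r_0}^3\norm u_r^2 .
\]
\end{proposition}

\begin{proof}
Let $s=r+1$. All identities between Taylor series below are taken on smooth functions.

\textbf{Step 1} (The energy in the Hamiltonian unknown). Let $E_2=\frac12\norm f_s^2$. If $G$ has symbol $e$ and degree $p$, then $\{H_2,G\}$ and $\{E_2,G\}$ have symbols $\ii\Omega_pe$ and $\ii\cM_pe$. Let $\chi$ be the cubic form with symbol $-\ii h_3/\Omega_3$. Then $\{H_2,\chi\}=H_3$. Writing $\mathrm{ad}_\chi=\{\cdot,\chi\}$, we get, up to an irrelevant constant,
\[
e^{-\mathrm{ad}_\chi}H=H_2+\widetilde H_4+O(f^5),\qquad\widetilde H_4=H_4-\tfrac12\{H_3,\chi\}.
\]
By Lemmas \ref{hsymbols} and \ref{brackets}(a), the symbol $\tilde h_4$ of $\widetilde H_4$ is in $\cL_4(N_3^\alpha N_4)$. Let $\widetilde E_4$ have symbol $(\cM_4/\Omega_4)\tilde h_4$. It belongs to $\cL_4(N_1^{2s}N_3N_4)$ by Lemma \ref{four}. Since $\cM_4$ vanishes on the resonant set, $\{E_2,\widetilde H_4\}+\{\widetilde E_4,H_2\}=0$. Thus
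\[
E=E_2+\{E_2,\chi\}+\tfrac12\{\{E_2,\chi\},\chi\}+\widetilde E_4
\]
satisfies $\{E,H\}=O(f^5)$. The choice of frame plays no role, since $E$ is translation invariant.

\textbf{Step 2} (Expansion of the change of variables). Put $v=f_x$ and $\psi=\pa^{-1}f$. In \eqref{chart},
\[
\sigma=x+\psi+\tfrac12\pa^{-1}(v^2-f^2)+O(f^3),\qquad\varphi\circ\sigma=v-2fv+4f^2v-\tfrac13v^3+O(f^4).
\]
The Lagrange inversion formula gives $u=v+u_2+u_3+O(f^4)$, with
\begin{align*}
u_2&=-2fv-\psi v',\\
u_3&=\Pi^\perp\big(4f^2v-\tfrac13v^3+2\psi v^2+3\psi fv'+\tfrac12\psi^2v''-\tfrac12v'\pa^{-1}(v^2-f^2)\big).
\end{align*}
The vector field $\pa^{-1}u_2=-\Pi^\perp(\psi f_x+f^2/2)$ is Hamiltonian. It is generated by
\[
\chi^\flat=\frac12\fint f^2\pa^{-1}f,
\]
whose symbol is a multiple of $\sum1/\xi_i$ and lies in $\cT\cap\Gamma(N_3^{-1})$. Regarding $u_2$ as a function of $v$, one computes
\[
\dd u_2[u_2]=4\psi v^2+5f^2v+\Big(\fint f^2\Big)v+6\psi fv'+\psi^2v''-\tfrac12v'\pa^{-1}(f^2).
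\]
If $\Phi^\flat$ is the formal time one flow of $\chi^\flat$, it follows that $\pa^{-1}u=\Phi^\flat(f)+\pa^{-1}X+O(f^4)$, where
\begin{equation}\label{X3}
X=u_3-\tfrac12\dd u_2[u_2]=\Pi^\perp\Big(\tfrac32f^2v-\tfrac13v^3-\tfrac12\Big(\fint f^2\Big)v+v'\pa^{-1}\big(\tfrac34f^2-\tfrac12v^2\big)\Big).
\end{equation}

\textbf{Step 3} (The energy in the unknown $u$). Let $F(u)$ be the Taylor polynomial of degree four of $e^{-\mathrm{ad}_{\chi^\flat}}E-\dd E_2[\pa^{-1}X]$, evaluated at $\pa^{-1}u$. Then $F(u(f))=E(f)+O(f^5)$. As functions of $\pa^{-1}u$,
\begin{align*}
F_3&=\{E_2,\chi-\chi^\flat\},\\
F_4&=\widetilde E_4+\tfrac12\{\{E_2,\chi\},\chi\}-\{\{E_2,\chi\},\chi^\flat\}+\tfrac12\{\{E_2,\chi^\flat\},\chi^\flat\}-\dd E_2[\pa^{-1}X].
\end{align*}
Since $\cM_3\in\Gamma(N_1^{2s}N_3)$, both $\{E_2,\chi\}$ and $\{E_2,\chi^\flat\}$ have symbols in $\Gamma(N_1^{2s}N_3^{1-\alpha})$. By Lemma \ref{brackets}(b), the first four terms of $F_4$ have symbols in $\cL_4(N_1^{2s}N_3N_4)$. Passing from $\pa^{-1}u$ to $u$ divides the symbols by $\prod(\ii j_i)$. The results lie in $\cL_p(N_1^{2r})$.

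The last term of $F_4$ is $-\fint(|D|^{2r}v)X$ with $v=u$. Off the resonant set, \eqref{X3} shows that its symbol is the symmetrization of a linear combination of
\[
|j_1|^{2r}\quad\text{and}\quad\frac{j_1|j_1|^{2r}+j_2|j_2|^{2r}}{j_1+j_2}=(2r+1)\int_0^1|tj_1-(1-t)j_2|^{2r}\dd t,
\]
each possibly multiplied by $1/(j_3j_4)$. As $2r>1$, these expressions satisfy the bounds of $\cL_4(N_1^{2r})$ everywhere. We use them to redefine the symbol on the resonant set. This changes $F_4$ by a form that is invariant under the linear flow.

\textbf{Step 4} (The estimate). By construction, the derivative of $F$ along \eqref{equ} has no Taylor terms of degree at most four. Hence
\[
\frac\dd{\dd\tau}F(u)=\sum_{p=2}^4\dd F_p(u)\big[R_{\ge6-p}(u)-V_{\ge5-p}(u)u_\sigma\big].
\]
Lemma \ref{transport} and \eqref{cauchy} give the result.
\end{proof}

\subsection{Energy estimates and proof of Theorem \ref{thm1}}

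If $\norm u_{r_0}$ is small, depending on $r$, then $F(u)\approx\norm u_r^2$. Gronwall's inequality then gives, for smooth solutions,
\begin{equation}\label{gronwall}
\norm{u(\tau)}_r\le2\norm{u(0)}_r\exp\Big(C_r\Big|\int_0^\tau\norm u_{r_0}^3\,\dd\tau'\Big|\Big).
\end{equation}
By \eqref{equiv}, $\norm{u(0)}_r\le C\eps$. A continuity argument and Proposition \ref{local} show that a smooth solution exists for $|\tau|\le c\,\eps^{-3}$ and satisfies $\norm{u(\tau)}_r\le4C\eps$. By \eqref{apriori}, this extends to data in $H^r_0$. Since $\ell=1+O(\eps)$, the times $t$ and $\tau$ are comparable, and \eqref{equiv} concludes the proof.\hfill$\Box$

\section{Optimality of the lifespan}

\subsection{A resonance between two waves and the boundary particles}

We return to the rotating frame. Call a homogeneous polynomial, scalar or function valued, \emph{admissible} if it is compatible with translations and its symbol grows at most polynomially. Such polynomials lose finitely many derivatives, and they are stable under composition and Poisson brackets. The Taylor terms of $H$ and $\cA$ are admissible.

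By \eqref{three} and Lemma \ref{four}, we can remove the cubic and the nonresonant quartic monomials of $H$ by formal Lie transforms with admissible generators. We obtain a formal canonical map $f=\Psi(g)=g+O(g^2)$ with $H\circ\Psi=H_2+Z_4+O(g^5)$, where $Z_4$ is the resonant part of $\widetilde H_4$. Thus, for real coefficients $B_{jk}$,
\begin{equation}\label{birk}
\dot g_j=-\ii\Big(\omega(j)+\sum_{k>0}B_{jk}|g_k|^2\Big)g_j+O(g^4),\qquad j>0 .
\end{equation}

Suppose now that $a,c$ are positive integers with
\begin{equation}\label{res}
\omega(c)=2\omega(a).
\end{equation}
Then $n:=c-2a>0$, by \eqref{three}. Put $\bS=\{\pm a,\pm c\}$. Indices outside $\bS$ are called \emph{normal}, and $g^\perp$ is the part of $g$ with normal indices.

In the particle equation $\dot x=\cA(\Psi(g);x)$, substitute $x=y+\Xi(g;y)$, with $\Xi$ a real polynomial in $g$ of degree three. A monomial $g_{j_1}\cdots g_{j_p}e^{\ii(j_1+\dots+j_p)y}$ is removed by dividing its coefficient by $\sum\omega(j_i)$. We remove the following monomials:
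\begin{itemize}
\item all the linear ones;
\item the quadratic ones with $j_1+j_2\ne0$, whose divisors are $\gtrsim\max|j_i|^{\alpha-1}$;
\item the cubic ones with all indices in $\bS$, except for $\pm(-a,-a,c)$. Their divisors are nonzero multiples of $\omega(a)$.
\end{itemize}
The terms of $\Xi$ are admissible, and the equation becomes
\begin{equation}\label{particle}
\dot y=\sum_{k>0}b_k|g_k|^2+2\Re\big(\mathsf C\,g_c\bar g_a^2e^{\ii ny}\big)+O(g^2g^\perp)+O(g^4).
\end{equation}
Define the detuning coefficients $d_k=B_{ck}-2B_{ak}-nb_k$ for $k=a,c$.

\begin{lemma}[Resonant values of $\alpha$]\label{resonant}
There is a countable dense set $\mathcal D\subset(0,1)$ such that for each $\alpha\in\mathcal D$ one can find $a,c$ satisfying \eqref{res} and the following conditions, where $|l|=|l_1|+|l_2|$ for $l\in\mathbb Z^2$:
\begin{enumerate}[\rm(i)]
\item $l_1a+l_2c\ne0$ for $0<|l|\le6$;
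\item $\omega(l_1a+l_2c)\ne(l_1+2l_2)\omega(a)$ for $|l|\in\{2,4\}$;
\item $d_c<0<d_a$;
\item $\mathsf C\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\alpha_0\in(0,1)$, put $\kappa=2^{1/\alpha_0}>2$, and let $a\to\infty$ with $c=\lfloor\kappa a\rfloor$. The function $\alpha\mapsto\omega(c)/\omega(a)$ converges locally uniformly to $\kappa^\alpha$. So \eqref{res} holds at some $\alpha_a$, with $\alpha_a\to\alpha_0$. We show that (i)--(iv) hold at $\alpha_a$ for large $a$, provided $\alpha_0$ avoids a discrete subset of $(0,1)$. These values $\alpha_a$ then form a dense set, from which we select a countable dense subset. In the limits below we write $\alpha$ for $\alpha_0$, and $p=1+\alpha$.

\textbf{Conditions (i) and (ii).} Condition (i) excludes finitely many $\kappa$. With $m=l_1+2l_2$, the limit of (ii) is
\[
l_1+l_22^{1/\alpha}\ne\sgn(m)|m|^{1/\alpha}.
\]
Exponentials with distinct bases are linearly independent, so equality holds identically in $\alpha$ only if $|l|\le1$. By analyticity, (ii) excludes a discrete set.

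\textbf{Condition (iii).} All the nonzero frequencies involved are comparable to $a$. By Lemma \ref{taylor}, for $j,k\in\{a,c\}$,
\[
B_{jk}=\alpha j\big(1-\tfrac12\delta_{jk}\big)q(j,k,-k)+O(a^{2-\alpha}),\qquad b_k=2\alpha P(k)+O(a).
\]
The first error includes the contribution of $\{H_3,\chi\}$. The second includes the terms of size $a^{1-\alpha}$ produced by $\Xi_1$. We have $q(j,k,-k)=2P(j)+2P(k)-P(j+k)-P(j-k)$. Put
\[
G(t)=t^{-2}\big(|1+t|^p+|1-t|^p-2\big).
\]
Using $\kappa^\alpha=2$, we obtain
\[
\frac{d_a}{\alpha P_\infty a^{2+\alpha}}\to2\big(2^\alpha-G(1/\kappa)\big),\qquad\frac{d_c}{\alpha P_\infty a^{2+\alpha}}\to2\kappa^2\big(G(\kappa)-2^\alpha\big).
\]
On $(0,1]$, the binomial series of $G$ has positive coefficients. Hence $G(1/\kappa)<G(1)=2^p-2<2^\alpha$. Moreover
\[
\kappa^2G(\kappa)=2\kappa^p-2+\kappa^{p-2}G(1/\kappa)<2\kappa^p=4\kappa,
\]
so $G(\kappa)<2^{2-1/\alpha}<2^\alpha$. This proves (iii).

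\textbf{Condition (iv).} Put $(k_1,k_2,k_3)=(-a,-a,c)$ and $w_l=\omega(k_l)$. Then $\sum k_l=n$ and $\sum w_l=0$. Substitute for $g$ a sum of three independent waves $e_l$, with wave numbers $k_l$. The coefficient of $e_1e_2e_3$ in \eqref{particle} is $2\mathsf C$. The quadratic frequency shifts in \eqref{birk} and \eqref{particle} do not affect it, since they only produce monomials containing some $|g_k|^2$. Below, $\{i,j,l\}=\{1,2,3\}$ and $k_{ij}=k_i+k_j$.

Let $\Psi_{ij}$ and $\Psi_{123}$ be the coefficients of $e_ie_j$ and $e_1e_2e_3$ in $\Psi$. Inserting $\Psi$ in \eqref{ham} and using Lemma \ref{taylor} gives
\[
\Psi_{ij}=-\frac{(2\beta+o(1))k_{ij}}{w_l+\omega(k_{ij})}=O(a^{1-\alpha}),\qquad\Psi_{123}=-\frac{\alpha\,n\,q(k_1,k_2,k_3)}{\omega(n)}+o(a^2).
\]
The coefficients of $\cA\circ\Psi$ are therefore
\begin{gather*}
A_l=2\beta+o(1),\qquad A_{ij}=\alpha Q(k_i,k_j)+O(a),\\
A_{123}=2\beta\Psi_{123}+\alpha\sum_lQ(k_l,k_{ij})\Psi_{ij}+o(a^2).
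\end{gather*}
Those of $\Xi$ are $\Xi_l=\ii A_l/w_l$ and $\Xi_{ij}=-\ii(A_{ij}+O(a^{1-\alpha}))/w_l$. Expanding $\cA(\Psi(g);y+\Xi)$, we find
\[
2\mathsf C=A_{123}+\sum_l\big(\ii k_lA_l\Xi_{ij}+\ii k_{ij}A_{ij}\Xi_l\big)+O(a^{2-2\alpha}).
\]
It follows that $\mathsf C/a^2\to\alpha\beta(P_\infty/\omega_\infty)\,\mathsf C_0(\alpha)$, where
\begin{equation}\label{C0}
\mathsf C_0=-\frac{n\,q(k_1,k_2,k_3)}{\omega(n)}+\sum_{l=1}^3\left(\frac{(k_l-k_{ij})Q(k_i,k_j)}{w_l}-\frac{k_{ij}Q(k_l,k_{ij})}{w_l+\omega(k_{ij})}\right).
\end{equation}
In \eqref{C0} we use the limiting values $k=(-1,-1,2^{1/\alpha})$, $\omega(\xi)=\sgn(\xi)|\xi|^\alpha$ and $P(\xi)=|\xi|^p$.

Since $2^{1/\alpha}>2$, no argument and no denominator in \eqref{C0} vanishes. So $\mathsf C_0$ is analytic on $(0,1)$. At $\alpha=1/2$ we have $k=(-1,-1,4)$, $w=(-1,-1,2)$ and $n=2$. The first term equals $6\sqrt6-10\sqrt2$. The summand $l=3$ equals $22+2\sqrt2$. The summands $l=1,2$ each equal $21-18\sqrt3+3\sqrt2+3\sqrt6$. Hence
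\[
\mathsf C_0(1/2)=64-2\sqrt2-36\sqrt3+12\sqrt6>28 .
\]
The zeros of $\mathsf C_0$ thus form a discrete set, and (iv) follows.
\end{proof}

\subsection{Compression of the boundary}

\begin{proposition}\label{compress}
Let $\alpha\in\mathcal D$. There are constants $\rho>0$ and $C_k$ with the following property. For all $M,k$, and for $\eta>0$ small enough depending on $M,k$, there is a smooth solution $f$ on $[0,M\eta^{-3}]$, with zero mean, such that $\norm{f(t)}_k\le C_k\eta$. Moreover the flow $x(t,x_0)$ of its boundary particles satisfies
\[
\min_{x_0}\pa_{x_0}x(M\eta^{-3},x_0)\le2e^{-\rho M}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1} (A partial normal form of degree five). Consider the quintic monomials of $H\circ\Psi$. By Lemma \ref{resonant}(i), none has all its indices in $\bS$. There are finitely many with exactly one normal index, and their divisors are nonzero by Lemma \ref{resonant}(ii).

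If exactly two indices are normal, the divisor has the form $\varpi+\omega(j)-\omega(j+m)$. Here $(\varpi,m)$ ranges over a finite set, and $m\ne0$ by Lemma \ref{resonant}(i). As $|j|\to\infty$, the divisor tends to $\varpi$, and if $\varpi=0$ it is $\gtrsim|j|^{\alpha-1}$ in modulus. It therefore vanishes for finitely many $j$ only, and is $\gtrsim|j|^{-1}$ otherwise.

One more admissible Lie transform, which does not change $\Psi$ up to degree three, gives
\[
H\circ\Psi=H_2+Z_4+Z_5+Z_6+O(g^7).
\]
Here $Z_5$ consists of finitely many monomials with exactly two normal indices, and of monomials with at least three. By Lemma \ref{resonant}(i), the monomials of $Z_6$ with no normal index depend only on $|g_a|^2$ and $|g_c|^2$.

\textbf{Step 2} (The solution). By Lemma \ref{resonant}(iii), we can fix $\rho_a,\rho_c>0$ with
\begin{equation}\label{tune}
d_a\rho_a^2+d_c\rho_c^2=0 .
\end{equation}
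Take $f(0)=\Psi_{\le5}(g^0)$, where $g^0=2\eta(\rho_a\cos ax+\rho_c\cos cx)$, and put $g=(\Psi^{-1})_{\le5}(f)$. The subscript denotes truncation of the formal series. Let $\nu=\norm{g^\perp}_0$. We make the bootstrap assumptions
\[
\norm f_2\le2\norm{g^0}_2,\qquad\nu\le\eta^{7/4}
\]
on an interval $[0,t_1]$ with $t_1\le M\eta^{-3}$. From now on, implicit constants may depend on $M$.

By \eqref{gronwall} and \eqref{equiv}, $f=O(\eta)$ in every $H^k$. So the formal identities hold with controlled errors. In every $H^k$ we have $g(0)=g^0+O(\eta^6)$, $f=\Psi_{\le5}(g)+O(\eta^6)$ and
\[
g_t=-\pa_x\nabla(H_2+Z_4+Z_5+Z_6)(g)+O(\eta^6).
\]
By interpolation, $g^\perp=O(\eta^{1.7})$ in every $H^k$.

Polynomials in the $|g_j|^2$ do not change any $|g_j|$. The finitely many monomials of $Z_5$ with two normal indices are bounded by $\eta^3\nu^2$. The rest of $Z_5$ is bounded by $\eta^2\eta^{5.1}$, and the terms of $Z_6$ with a normal index by $\eta^5\eta^{1.7}$. The same bounds hold for their brackets with $\nu^2$ and $|g_j|^2$. Hence, for $j=a,c$,
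\[
\Big|\frac\dd{\dd t}\nu^2\Big|+\Big|\frac\dd{\dd t}|g_j|^2\Big|\lesssim\eta^3\nu^2+\eta^{6.7}.
\]
Gronwall's inequality gives
\begin{equation}\label{actions}
\nu^2=O(\eta^{3.7}),\qquad|g_j|^2=\eta^2\rho_j^2+O(\eta^{3.7}).
\end{equation}
In particular $\norm{f(t)}_k=(1+o(1))\norm{g^0}_k$. For small $\eta$ this improves both bootstrap assumptions, so the solution exists on $[0,M\eta^{-3}]$. The equation for $g_j$ also gives
\begin{equation}\label{phases}
\frac\dd{\dd t}\arg g_j=-\omega(j)-\eta^2(B_{ja}\rho_a^2+B_{jc}\rho_c^2)+O(\eta^{3.4}),\qquad j=a,c .
\end{equation}

\textbf{Step 3} (The particles). Along this solution, the error terms in \eqref{particle} and the normal part of its first sum are $O(\eta^{3.4})$ in $C^1_y$. Put
\[
\Theta=ny+\arg g_c-2\arg g_a+\arg\mathsf C .
\]
In $\dot\Theta$, the terms of order $1$ cancel by \eqref{res}, and those of order $\eta^2$ cancel by \eqref{tune}. By \eqref{particle}, \eqref{actions} and \eqref{phases},
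\[
\eta^{-3}\dot\Theta=\rho\cos\Theta+O(\eta^{0.4})\quad\text{in }C^1_\Theta,\qquad\rho=2n|\mathsf C|\rho_a^2\rho_c>0 .
\]
The limiting equation has the attracting equilibrium $\pi/2$. Thus the derivative of the flow at time $M\eta^{-3}$, at the initial point $\Theta=\pi/2$, tends to $e^{-\rho M}$ as $\eta\to0$. Finally, $\pa x/\pa y=1+O(\eta)$.
\end{proof}

\subsection{Amplification of high frequencies and proof of Theorem \ref{thm2}}

\begin{lemma}\label{amplify}
Let $r>r_0$, and let $u$ be a smooth solution of \eqref{equ} on $[0,\tau_*]$ with $\norm u_{r_0}\le\delta/2$. Let $\Sigma_\tau$ be the flow of $V(u)$, and assume $\min\pa_y\Sigma_{\tau_*}\le J\le1$. For every $\eps'>0$ there is a smooth solution $\tilde u$ on $[0,\tau_*]$, with $\norm{\tilde u}_{r_0}<\delta$, such that
\[
\norm{(\tilde u-u)(0)}_r\le\eps',\qquad\norm{(\tilde u-u)(\tau_*)}_r\ge c_r\,\eps'/J .
\]
The constant $c_r>0$ does not depend on $u,\tau_*,J,\eps'$.
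\end{lemma}

\begin{proof}
Choose a smooth $0\le\phi_0\le1$, supported where $\pa_y\Sigma_{\tau_*}<2J$, and a smooth $\phi$ with $\norm\phi_0=1$, supported where $\phi_0=1$. Let $u^m=u+w$ be the solution with
\[
w(0)=\eps'm^{-r}\Pi^\perp(\phi\cos m\sigma),\qquad m\to\infty .
\]
Then $\norm{w(0)}_r\to\eps'/\sqrt2$. As long as $\norm{u^m}_{r_0}<\delta$, \eqref{apriori} shows that $w$ is bounded in $H^r$ and tends to $0$ in $H^{r_0-1}$, hence in $H^{r_0}$. So for large $m$ the solution exists on $[0,\tau_*]$, and $w(\tau)\rightharpoonup0$ in $H^r$ for each $\tau$.

Write $V=V(u)$, $V^m=V(u^m)$ and $W=|D|^rw$. Below, $o(1)$ denotes terms that are uniformly bounded and tend to zero for each $\tau$. Cauchy's estimate and Proposition \ref{arc}(iii) give
\[
R(u^m)-R(u)=\dd R(u)w+o(1)=-2\Pi^\perp(Sw)+o(1)\quad\text{in }H^r .
\]
The difference $V^m-V$ is bounded in $H^{r+1-\gamma}$ and tends to $0$ in $H^{b+1}$. Hence $(V^m-V)u_\sigma=o(1)$ in $H^r$. Splitting the frequencies as in Lemma \ref{transport}, we also have
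\[
\norm{[|D|^r,V^m-V]w_\sigma}_0\lesssim\norm{V^m-V}_{b+1}\norm w_r+\norm{V^m-V}_{r+1-\gamma}\norm w_{r_0}=o(1).
\]
Since $V$ and $S$ are smooth, symbolic calculus now yields
\[
W_\tau+\ii\omega(D)W+V^mW_\sigma+(rV_\sigma+2S)W=o(1)\quad\text{in }L^2 .
\]

Define a smooth weight $\Phi$ by
\[
\Phi(\tau,\Sigma_\tau(y))=\phi_0(y)\,(\pa_y\Sigma_\tau(y))^{2r+3}\,\big(\ell(\tau)/\ell(0)\big)^4 .
\]
As $S=V_\sigma+\ell_\tau/\ell$, it solves $\Phi_\tau+(V\Phi)_\sigma=(2rV_\sigma+4S)\Phi$. The commutator $[\Phi,\omega(D)]$ is compact on $L^2$ because $\alpha<1$, and $V^m\to V$ in $C^1$. Therefore $\frac\dd{\dd\tau}\fint\Phi W^2=o(1)$. By dominated convergence,
\[
\tfrac12\eps'^2=\lim_{m\to\infty}\fint\Phi W^2\Big|_{\tau=\tau_*}\lesssim_rJ^{2r+3}\liminf_{m\to\infty}\norm{w(\tau_*)}_r^2 .
\]
Take $\tilde u=u^m$ with $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) Let $\alpha\in\mathcal D$. Take the solution of Proposition \ref{compress} with $\eta=c_1\eps$, and apply Lemma \ref{amplify} with $\eps'=c_1\eps$. The particle flows in $x$ and in $\sigma$ are conjugate by maps that are $C^1$-close to rotations, so we can take $J=4e^{-\rho M}$. By \eqref{equiv}, if $c_1=c_1(\alpha,s)$ is small, both $u$ and $\tilde u$ come from data with $\norm{h(0)}_s\le\eps$. For both solutions, $\tau_*$ corresponds to a time $t\le2M\eta^{-3}$.

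If $T_{\alpha,s}(\eps,K)>2M\eta^{-3}$ and $\eps$ is small, then
\[
\tfrac14c_rc_1\eps\,e^{\rho M}\le\norm{u(\tau_*)}_r+\norm{\tilde u(\tau_*)}_r\le C_sK\eps .
\]
This is false for $M=C'\log K$, with $C'=C'(\alpha,s)$ large. Statement (i) follows.

(ii) For $k\in\mathbb N$, let $\mathcal U_k$ be the interior of the set of $\alpha$ for which there are $\eta<1/k$ and a smooth solution of \eqref{equ} on some interval $[0,\tau_*]$ with
\[
\norm{u(0)}_k\le\eta,\qquad\sup_\tau\norm{u(\tau)}_1<\frac1k,\qquad\tau_*<\frac{\log(1/\eta)}{k\eta^3},\qquad\min\pa_y\Sigma_{\tau_*}<\frac1k .
\]
For $\alpha\in\mathcal D$, Proposition \ref{compress} provides such a solution: first take $M$ large, then the amplitude small. By Proposition \ref{local}, the same datum works for all nearby $\alpha$. Thus $\mathcal D\subset\mathcal U_k$, and $\mathcal G=\bigcap_k\mathcal U_k$ is a dense $G_\delta$ set.

Let $\alpha\in\mathcal G$, and fix $s$ and $K$. For large $k$, apply Lemma \ref{amplify} to the corresponding solution, with $J=1/k$ and $\eps'=\eta$. Both data satisfy $\norm{h(0)}_s\le\eps_k:=C_s\eta$. Since $c_rk\to\infty$, the argument of (i) gives, for large $k$,
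\[
T_{\alpha,s}(\eps_k,K)\le2\tau_*\lesssim_s\frac{\log(1/\eps_k)}{k\,\eps_k^3}.
\]
As $\eps_k\to0$, this proves (ii).
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{99}
\bibitem{AA} A. Ai, O.-N. Avadanei, \emph{Low regularity well-posedness for the generalized surface quasi-geostrophic front equation}, arXiv:2311.07551.
\bibitem{BCGS} M. Berti, S. Cuccagna, F. Gancedo, S. Scrobogna, \emph{Paralinearization and extended lifespan for solutions of the $\alpha$-SQG sharp front equation}, arXiv:2310.15963.
\bibitem{BFP} M. Berti, R. Feola, F. Pusateri, \emph{Birkhoff normal form and long time existence for periodic gravity water waves}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{CCZ} \'A. Castro, D. C\'ordoba, F. Zheng, \emph{The lifespan of classical solutions for the inviscid surface quasi-geostrophic equation}, arXiv:2007.04692.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$}, J. Amer. Math. Soc. 16 (2003).
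\bibitem{Ga} F. Gancedo, \emph{Existence for the $\alpha$-patch model and the QG sharp front in Sobolev spaces}, Adv. Math. 217 (2008).
\bibitem{GP} F. Gancedo, N. Patel, \emph{On the local existence and blow-up for generalized SQG patches}, Ann. PDE 7 (2021).
\bibitem{GIP} J. G\'omez-Serrano, A. D. Ionescu, J. Park, \emph{Quasiperiodic solutions of the generalized SQG equation}, arXiv:2303.03992.
\bibitem{HHM} Z. Hassainia, T. Hmidi, N. Masmoudi, \emph{KAM theory for active scalar equations}, arXiv:2110.08615.
\bibitem{HLS} T. Y. Hou, J. S. Lowengrub, M. J. Shelley, \emph{Removing the stiffness from interfacial flows with surface tension}, J. Comput. Phys. 114 (1994).
\bibitem{HITW} J. K. Hunter, M. Ifrim, D. Tataru, T. K. Wong, \emph{Long time solutions for a Burgers--Hilbert equation via a modified energy method}, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{IKT} H. Inci, T. Kappeler, P. Topalov, \emph{On the regularity of the composition of diffeomorphisms}, Mem. Amer. Math. Soc. 226 (2013).
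\bibitem{KL} A. Kiselev, X. Luo, \emph{The $\alpha$-SQG patch problem is illposed in $C^{2,\beta}$ and $W^{2,p}$}, arXiv:2306.04193.
\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante, S. Terracina, \emph{Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.
\bibitem{MM} A. Maspero, F. Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, Arch. Ration. Mech. Anal. 250 (2026), no. 3.
\bibitem{MMS} R. Montalto, F. Murgante, S. Scrobogna, \emph{Quadratic lifespan for the sublinear $\alpha$-SQG sharp front problem}, arXiv:2402.06364.
\end{thebibliography}
\end{footnotesize}

\end{document}
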